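\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\id}{id}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

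\title[Asymptotic dimension of convex domains]{Asymptotic dimension of convex domains and uniformly contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the asymptotic dimension of the Hilbert metric on a properly convex domain, and of the Kobayashi metric on a convex domain without complex lines, is the real dimension of the domain. Affine rescaling shows that it is finite. We then show that a uniformly contractible $n$-manifold of bounded geometry has asymptotic dimension $n$ or $\infty$. This dichotomy also applies to closed aspherical manifolds, and it shows that Teichm\"uller space has asymptotic dimension $6g-6$. A version for complexes determines the asymptotic dimension of the mapping class group up to an error of one.
\end{abstract}

\maketitle

{\small
\setcounter{tocdepth}{1}
\tableofcontents
}

\section{Introduction}

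In this paper we compute the asymptotic dimension of the Hilbert and Kobayashi metrics on convex domains. Mineyama and Oguni~\cite{MO2018} showed that every two-dimensional Hilbert geometry has asymptotic dimension two, and the problem in higher dimensions was left open. Our starting point is the method that Zimmer~\cite{Z2016}, following Benoist~\cite{B2003} and Frankel~\cite{F1991}, used to study Gromov hyperbolicity. One normalizes the domain at each of its points by an affine map, and the normalized domains form a precompact family on which the metric is uniformly controlled.

A convex domain in $\Cb^n$ is called \emph{$\Cb$-proper} if it contains no complex affine line. We will prove:

\begin{theorem}\label{thm:main} \
\begin{enumerate}
\item Suppose $\Omega \subset \Pb(\Rb^{n+1})$ is a properly convex domain with its Hilbert metric. Then $\asdim \Omega = n$.
\item Suppose $\Omega \subset \Cb^n$ is a $\Cb$-proper convex domain with its Kobayashi metric. Then $\asdim \Omega = 2n$.
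\end{enumerate}
\end{theorem}

\begin{remark} \
\begin{enumerate}
\item Nothing is assumed about the boundary or the automorphism group of $\Omega$. Besides the planar case, the value was known for polytopes~\cite{Be2009}, for symmetric domains~\cite{CG2004}, and for divisible domains with Gromov hyperbolic metric~\cite{BL2008}.
\item By a theorem of Yu~\cite{Y1998}, all the spaces in Theorem~\ref{thm:main} satisfy the coarse Baum--Connes conjecture. For planar Hilbert geometries this is in~\cite{MO2018}.
\end{enumerate}
\end{remark}

The proof has two ingredients. The first comes from rescaling. Let $\Aff^+(\Rb^m)$ be the group of orientation preserving affine transformations of $\Rb^m$, with a left invariant Riemannian metric.

\begin{theorem}\label{thm:rescaling}
Suppose $\Omega$ is one of the metric spaces in Theorem~\ref{thm:main} and $m$ is its real dimension. Then
\begin{enumerate}
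\item $\Omega$ coarsely embeds in $\Aff^+(\Rb^m)$, and so $\asdim \Omega < \infty$,
\item $\Omega$ is uniformly contractible, and
\item the metric is bi-Lipschitz to a Riemannian metric of bounded geometry.
\end{enumerate}
\end{theorem}

\begin{remark}
The embedding sends a point to the inverse of its normalizing map. For projective automorphisms of $\Omega$, a related comparison between Hilbert distances and singular values appears in~\cite{DGK2024}. Parts (2) and (3) are essentially known, see~\cite{MO2018, F1991, Ye2009}, and we include short proofs. The upper bound given by part (1) is quadratic in $m$.
\end{remark}

The second ingredient turns any finite upper bound into the exact value. It does not involve convexity.

\begin{theorem}\label{thm:dichotomy}
Suppose $X$ is a uniformly contractible simplicial complex of bounded geometry and dimension $n \geq 1$, and $\asdim X < \infty$. Then
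\begin{enumerate}
\item $\asdim X \leq n+1$, and
\item if $X$ is a manifold without boundary, then $\asdim X = n$.
\end{enumerate}
\end{theorem}

It has been a standing question whether the asymptotic dimension of a group with a finite classifying space, when it is finite, equals the cohomological dimension (see~\cite{BD2008, D2009} for background). Theorem~\ref{thm:dichotomy} answers this for manifold groups and comes within one in general:

\begin{corollary}\label{cor:groups} \
\begin{enumerate}
\item Suppose $M$ is a closed aspherical triangulable $n$-manifold. Then $\asdim \pi_1(M)$ is either $n$ or $\infty$.
\item Suppose $\Gamma$ has a finite classifying complex and $\cd \Gamma \geq 3$. Then $\asdim \Gamma$ is $\cd \Gamma$, $\cd \Gamma+1$, or $\infty$.
\end{enumerate}
\end{corollary}

The value $\infty$ occurs in part (1), by an example of Sapir~\cite{S2014}.

The Teichm\"uller metric is another instance of the Kobayashi metric, and the same argument applies to it. Let $\Tc_g$ and $\Mod_g$ be the Teichm\"uller space and the mapping class group of a closed surface of genus $g \geq 2$.

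\begin{corollary}\label{cor:teich}
With the Teichm\"uller metric, $\asdim \Tc_g = 6g-6$. Moreover
\begin{align*}
4g-5 \leq \asdim \Mod_g \leq 4g-4.
\end{align*}
\end{corollary}

\begin{remark}
Bestvina, Bromberg, and Fujiwara~\cite{BBF2015} proved that both dimensions are finite, and our proof uses their theorem. They asked whether $\asdim \Mod_g$ is the virtual cohomological dimension $4g-5$. The best upper bounds that we know of, due to Behrstock, Hagen, and Sisto~\cite{BHS2017}, are quadratic in $g$. We do not decide between $4g-5$ and $4g-4$.
\end{remark}

\subsection{Motivation from dimension theory}

By a theorem of Alexandroff, the dimension of a finite dimensional compact metric space is detected by integral cohomology. Dranishnikov~\cite{D2009} proved an asymptotic analogue, in which cohomology is computed with \emph{bounded} integer cochains. Section~\ref{sec:reduce} is a self-contained version of his obstruction argument. It shows that the top dimensional simplices in the nerve of a cover can be removed once a certain cocycle has an integer primitive whose size does not depend on the scale.

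The new step is to produce such a primitive, which we do in Section~\ref{sec:cochains}. Over $\Rb$ the cocycle can be spread out until it is so small that even a very inefficient chain homotopy gives a bounded primitive. To make this primitive integral we reduce it modulo $\Zb$, using the fact that every $\Rb/\Zb$-valued cochain has a bounded lift. (This fact is familiar from bounded cohomology, see~\cite{Ge1992}.) The remaining obstruction lies one degree lower, which explains the bound $n+1$. On a manifold it amounts to one number for each component of a large set, and that number can be spread out as well.

A dichotomy of a similar kind, for graphs of large girth, is due to Yamauchi~\cite{Ya2017}. Our argument leaves the following open:

\begin{question}
Can the value $\cd \Gamma + 1$ occur in Corollary~\ref{cor:groups}?
\end{question}

\section{Preliminaries}

\subsection{Some notation}

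\begin{itemize}
\item $\norm{\cdot}$ is the Euclidean norm or the associated operator norm, and $\norm{\cdot}_1$ is the $\ell^1$-norm.
\item $B(x,r)$ is the closed ball of radius $r$ about $x$ in a metric space.
\item $C_k(Y)$ is the group of oriented simplicial $k$-chains of $Y$ with integer coefficients. Cochains are homomorphisms on $C_k(Y)$, and $\delta u = u \circ \partial$.
\item For a real cochain $u$, $\abs{u}$ is the supremum of its absolute values on simplices, and $\overline{u}$ is its reduction modulo $\Zb$.
\end{itemize}

\subsection{The Hilbert and Kobayashi metrics}

Let $\Fb$ be $\Rb$ or $\Cb$, and let $\Omega \subset \Fb^n$ be a convex domain which contains no affine $\Fb$-line. A properly convex projective domain has this form, with $\Fb = \Rb$, in a suitable affine chart. For $x \in \Omega$ let
\begin{align*}
B_x = \{ v \in \Fb^n : x + \zeta v \in \Omega \text{ for all } \zeta \in \Fb \text{ with } \abs{\zeta} \leq 1\}.
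\end{align*}
This set is open, convex, and balanced. It contains no line, so it is bounded. Hence it is the open unit ball of a norm $\norm{\cdot}_x$.

The Hilbert distance (when $\Fb = \Rb$) and the Kobayashi distance (when $\Fb = \Cb$) are obtained by integrating an infinitesimal metric $F_\Omega$, and in both cases
\begin{align*}
\tfrac{1}{2}\norm{v}_x \leq F_\Omega(x;v) \leq \norm{v}_x.
\end{align*}
For the Hilbert metric this is immediate from the formula $F_\Omega(x;v) = \frac12(1/t_+ + 1/t_-)$, where $x \pm t_\pm v \in \partial\Omega$. For the Kobayashi metric see~\cite[Section 2]{Z2016}. So we may replace either distance by the length metric $d_\Omega$ of the norms $\norm{\cdot}_x$.

\subsection{Asymptotic dimension}

A family of subsets of a metric space has \emph{$r$-multiplicity at most $k$} if every ball of radius $r$ meets at most $k$ of them. Following Gromov~\cite{G1993}, $\asdim Y \leq N$ means that for every $r$ the space $Y$ has a cover by uniformly bounded sets with $r$-multiplicity at most $N+1$. Shrinking the sets, we can take the cover to be a partition.

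A map $f$ is a \emph{coarse embedding} if a set of pairs $(x,y)$ has bounded distances exactly when the pairs $(f(x),f(y))$ do. Asymptotic dimension is a quasi-isometry invariant, and the source of a coarse embedding has asymptotic dimension at most that of the target~\cite{BD2008}. We will use:

\begin{theorem}\cite{CG2004}\label{thm:lie}
A connected Lie group with a left invariant Riemannian metric has finite asymptotic dimension.
\end{theorem}

\subsection{Bounded geometry}

A metric space is \emph{uniformly contractible} if for every $R$ there is an $R'$ such that each ball $B(x,R)$ is null-homotopic in $B(x,R')$.

A connected simplicial complex has \emph{bounded geometry} if the number of simplices containing a vertex is uniformly bounded. It carries the path metric in which all simplices are regular with unit edges. A complete Riemannian manifold has \emph{bounded geometry} if its injectivity radius is bounded below and each covariant derivative of its curvature tensor, including the tensor itself, is bounded.

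\begin{theorem}\cite{A1994, Bo2020}\label{thm:triangulation}
Suppose $M$ is a connected Riemannian manifold of bounded geometry. Then there is a simplicial complex $X$ of bounded geometry and a homeomorphism $X \rightarrow M$ which is a quasi-isometry.
\end{theorem}

\part{Convex domains}

\section{Normalizing by affine maps}

In this section we prove parts (1) and (2) of Theorem~\ref{thm:rescaling}. Fix $\Omega$ and identify $\Fb^n$ with $\Rb^m$. We begin by describing how the norm depends on the point.

\begin{lemma}\label{lem:norms}
Suppose $x,y \in \Omega$ and $D = d_\Omega(x,y)$.
\begin{enumerate}
\item If $t = \norm{y-x}_x < 1$, then $\norm{\cdot}_y \leq (1-t)^{-1}\norm{\cdot}_x$.
\item We have $\norm{\cdot}_y \leq e^{D}\norm{\cdot}_x$ and $\norm{y-x}_x \leq e^D-1$.
\item If $C \geq 1$ and $\norm{\cdot}_y \leq C\norm{\cdot}_x$, then the line segment $[x,y]$ has length at most $C\norm{y-x}_x$.
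\end{enumerate}
\end{lemma}

\begin{proof}
If $\norm{v}_x < 1-t$ and $\abs{\zeta} \leq 1$, then $y + \zeta v \in x + B_x \subset \Omega$. So $(1-t)B_x \subset B_y$, which is part (1).

Let $\gamma$ be a piecewise $C^1$ curve from $x$ to $y$ of length $\ell$, and let $v \neq 0$. By part (1) the function $\log \norm{v}_{\gamma(t)}$ is locally Lipschitz, and its derivative has absolute value at most $\norm{\gamma'(t)}_{\gamma(t)}$ almost everywhere. So the norms at two points of $\gamma$ differ by a factor of at most $e^a$, where $a$ is the length of the arc between them. In particular
\begin{align*}
\norm{y-x}_x \leq \int \norm{\gamma'(t)}_x dt \leq \int_0^\ell e^a da = e^\ell-1.
\end{align*}
Taking the infimum over $\gamma$ gives part (2).

Finally, if $z = (1-t)x+ty$ with $t \in [0,1]$, then by convexity
\begin{align*}
B_z \supset (1-t)B_x + tB_y \supset C^{-1}B_x.
\end{align*}
This gives part (3).
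\end{proof}

By John's theorem, for each $x \in \Omega$ there is a map $A_x \in \Aff^+(\Rb^m)$ with $A_x(x) = 0$ whose linear part $L_x$ satisfies
\begin{align}\label{eq:john}
\norm{L_x v} \leq \norm{v}_x \leq \sqrt{m}\norm{L_x v}
\end{align}
for all $v$. The sets $A_x \Omega$ are the normalized domains of the rescaling method. Instead of taking limits of these domains, we keep track of the maps $A_x$.

\begin{proposition}\label{prop:embedding}
The map $x \mapsto A_x^{-1}$ is a coarse embedding of $(\Omega, d_\Omega)$ in $\Aff^+(\Rb^m)$.
\end{proposition}

\begin{proof}
The distance from $A_x^{-1}$ to $A_y^{-1}$ is the distance from the identity to the map
\begin{align*}
A_xA_y^{-1} : w \mapsto A_x(y) + L_xL_y^{-1}w.
\end{align*}
Bounded subsets of the group are exactly the relatively compact ones. So this distance is bounded on a set of pairs exactly when the three quantities
\begin{align*}
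\norm{A_x(y)}, \quad \norm{L_xL_y^{-1}}, \quad \norm{L_yL_x^{-1}}
\end{align*}
are bounded on it.

If $d_\Omega(x,y) \leq D$, then all three are at most $\sqrt{m}e^D$, by Lemma~\ref{lem:norms} and Equation~\eqref{eq:john}. Conversely, suppose all three are at most $C$, where $C \geq 1$. Then $\norm{\cdot}_y \leq \sqrt{m}C\norm{\cdot}_x$ and $\norm{y-x}_x \leq \sqrt{m}C$. So $d_\Omega(x,y) \leq mC^2$ by Lemma~\ref{lem:norms}.
\end{proof}

Together with Theorem~\ref{thm:lie}, this proves part (1) of Theorem~\ref{thm:rescaling}. For part (2), suppose $d_\Omega(x,y) \leq R$. By Lemma~\ref{lem:norms} the segment $[x,y]$ has length at most $e^{2R}$. So the straight line homotopy contracts $B(x,R)$ to $x$ inside $B(x,e^{2R})$.

\section{A Riemannian metric}

In this section we prove part (3) of Theorem~\ref{thm:rescaling}, using the maps $A_x$ as charts.

Let $\epsilon = 1/(2\sqrt{m})$, $\epsilon_0 = \log(1+\epsilon/2)$, and $E = \{w \in \Rb^m : \norm{w} < \epsilon\}$. Lemma~\ref{lem:norms} and Equation~\eqref{eq:john} imply the following.
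\begin{enumerate}
\item If $\norm{y-x}_x \leq 1/2$, then $y \in \Omega$ and $d_\Omega(x,y) \leq 2\norm{y-x}_x$. In particular $A_x^{-1}E \subset B(x,1)$.
\item If $d_\Omega(x,y) \leq \epsilon_0$, then $\norm{A_x(y)} \leq \epsilon/2$.
\end{enumerate}
Let $\{x_j\}$ be a maximal $\epsilon_0$-separated subset of $\Omega$. Fix a smooth function $\chi \geq 0$ with compact support in $E$ which equals one when $\norm{w} \leq \epsilon/2$. With $g_0$ the Euclidean metric, define
\begin{align*}
g = \sum_j A_{x_j}^*(\chi g_0).
\end{align*}

Fix $x \in \Omega$. If the $j^{th}$ term does not vanish on $A_x^{-1}E$, then $d_\Omega(x,x_j) \leq 2$. For two such indices $j \neq k$, statement (1) gives $\norm{x_k-x_j}_{x_j} \geq \epsilon_0/2$, and so
\begin{align*}
\norm{A_x(x_j)} \leq e^2 \quad \text{and} \quad \norm{A_x(x_k) - A_x(x_j)} \geq \frac{\epsilon_0}{2e^2\sqrt{m}}.
\end{align*}
Thus the number of such indices is bounded in terms of $m$. For each of them, the proof of Proposition~\ref{prop:embedding} shows that $A_{x_j}A_x^{-1}$ lies in a fixed compact subset of $\Aff^+(\Rb^m)$. By statement (2), at every point some term has $\chi = 1$.

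So in the chart $A_x$ the metric $g$ is uniformly equivalent to $g_0$ on $E$, and each derivative of its coefficients is bounded independently of $x$. Every point of $\Omega$ is the center of such a chart. Hence $g$ is complete and has bounded geometry. By Equation~\eqref{eq:john}, it is bi-Lipschitz to $d_\Omega$. This completes the proof of Theorem~\ref{thm:rescaling}.

\part{Lowering the asymptotic dimension}

In this part $X$ is a uniformly contractible simplicial complex of bounded geometry and dimension $n \geq 1$. Let $V$ be its vertex set, with the edge path metric $d$. Then $V$ is quasi-isometric to $X$, and from now on balls are taken in $V$.

When $X$ is a manifold it is contractible, hence orientable and non-compact. In that case we orient its $n$-simplices coherently.

\section{Rips complexes and nerves}

For $s \geq 1$ let $X_s$ be the \emph{Rips complex}, whose simplices are the finite subsets of $V$ of diameter at most $s$. Notice that $X \subset X_s$. The following lemma is standard.

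\begin{lemma}\label{lem:straighten}
For any $s \geq 1$ and $N \geq 1$ there are numbers $S \geq s$, $L \geq 1$ and homomorphisms
\begin{align*}
T : C_k(X_s) \rightarrow C_k(X), \qquad H : C_k(X_s) \rightarrow C_{k+1}(X_S) \qquad (0 \leq k \leq N)
\end{align*}
such that
\begin{enumerate}
\item $\partial T = T\partial$, $T$ is the identity on $C_k(X)$, and $\partial H + H\partial = \id - T$,
\item for every simplex $\tau$ the chains $T\tau$ and $H\tau$ have $\ell^1$-norm at most $L$, and all their vertices are within distance $S$ of every vertex of $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on $k$, increasing $S$ and $L$ at each step. In degree zero let $T = \id$ and $H=0$.

Let $\tau$ be a $k$-simplex of $X_s$ with $k \geq 1$. If $\tau$ is in $X$, set $T\tau = \tau$. Otherwise $T\partial\tau$ is a reduced cycle of bounded norm in a ball of bounded radius about a vertex of $\tau$. By uniform contractibility it is a boundary in the subcomplex of $X$ spanned by a larger ball of bounded radius. By bounded geometry these subcomplexes fall into finitely many isomorphism classes, and each has only finitely many chains of a given norm. So there is a filling of uniformly bounded norm, which we take as $T\tau$.

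Now $\tau - T\tau - H\partial\tau$ is a cycle of bounded norm whose vertices are at bounded distance from $\tau$. Let $H\tau$ be the cone on this cycle from a vertex of $\tau$.
\end{proof}

If $u$ is a cocycle of degree $k \leq N$ on $X_S$, with any coefficients, then on $X_s$ we have
\begin{align}\label{eq:homotopy}
u = uT + \delta(uH).
\end{align}
Since $X$ has dimension $n$, the term $uT$ vanishes when $k > n$.

We will also use prisms. Fix a total order on $V$. Given two maps $\alpha, \beta$ defined on $V$ and a simplex with vertices $x_0 < \dots < x_k$, let
\begin{align*}
\Pi[x_0,\dots,x_k] = \sum_{i=0}^k (-1)^i [\alpha x_0, \dots, \alpha x_i, \beta x_i, \dots, \beta x_k].
\end{align*}
Then $\partial \Pi + \Pi\partial = \beta_* - \alpha_*$. As a first application we recall the well known lower bound.

\begin{lemma}\label{lem:lower}
If $X$ is a manifold, then $\asdim X \geq n$.
\end{lemma}

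\begin{proof}
Suppose not. Then $V$ has a partition into sets of diameter at most some $D$, with $1$-multiplicity at most $n$. Choose a point in each set and let $\pi$ send every vertex to the chosen point of its set. For $s = 2D+1$ this defines a simplicial map $\pi: X \rightarrow X_s$ which collapses every $n$-simplex.

Let $[X]$ be the locally finite fundamental cycle. Since $\pi_*[X]=0$, the prism between $\pi$ and the inclusion gives a locally finite $(n+1)$-chain $Y$ in $X_s$ with $\partial Y = [X]$. Take $T$ from Lemma~\ref{lem:straighten} with $N=n+1$. It extends to locally finite chains and vanishes in degree $n+1$. So $[X] = T[X] = \partial TY = 0$, a contradiction.
\end{proof}

Next suppose $\{U_i\}_{i \in I}$ is a partition of $V$ with $R$-multiplicity at most $N+1$. Its \emph{$R$-nerve} $P$ is the complex whose simplices are the sets of indices $i$ for which the $U_i$ meet a common ball of radius $R$. Then $\dim P \leq N$. We realize $P$ in $\ell^1(I)$, with the unit vectors as vertices.

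Let $\kappa: V \rightarrow P$ send each point of $U_i$ to the vertex $i$. For $0 < \rho < R$, define the \emph{$\rho$-smoothing} $f : V \rightarrow P$ of $\kappa$ by
\begin{align*}
f(x) = \frac{w(x)}{\norm{w(x)}_1} \quad \text{where} \quad w_i(x) = \max\left\{ 0, 1 - \frac{d(x,U_i)}{\rho}\right\}.
\end{align*}

\begin{observation}\label{obs:smoothing}
If $d(x,y) \leq R-\rho$, then $\kappa(y)$ and $f(y)$ lie in the simplex of $P$ determined by the ball $B(x,R)$, and
\begin{align*}
\norm{f(x)-f(y)}_1 \leq \frac{2(N+1)}{\rho}d(x,y).
\end{align*}
\end{observation}

Indeed, if $w_i(x)$ or $w_i(y)$ is non-zero then $U_i$ meets $B(x,R)$. There are at most $N+1$ such indices, each $w_i$ is $\rho^{-1}$-Lipschitz, and $\norm{w}_1 \geq 1$.

\section{Bounded integer cochains}\label{sec:cochains}

For the rest of this part we fix an integer $N$ such that
\begin{align}\label{eq:range}
N \geq n+2, \quad \text{or} \quad N = n+1 \text{ and $X$ is a manifold.}
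\end{align}
In particular $N \geq 2$.

A cochain is \emph{supported in} a set $Z \subset V$ if it vanishes on every simplex which is not contained in $Z$. Given a partition $\{U_i\}$ of $V$ and a list $\sigma = (i_0,\dots,i_N)$ of distinct indices, let
\begin{align*}
Z_\sigma(t) = \{ x \in V : d(x,U_i) \leq t \text{ for all } i \in \sigma\}.
\end{align*}
The $t'$-neighborhood of $Z_\sigma(t)$ is contained in $Z_\sigma(t+t')$. Also define an integer $N$-cochain by
\begin{align*}
c_\sigma[x_0,\dots,x_N] = \det\Big( \mathbf{1}_{U_{i_a}}(x_b) \Big)_{0 \leq a,b \leq N}.
\end{align*}
So $c_\sigma$ is $\pm 1$ on the simplices that $\kappa$ maps onto $\sigma$, and zero on all others.

The goal of this section is the following proposition. The essential point is that the bound on $m_\sigma$ does not depend on $s$.

\begin{proposition}\label{prop:primitive}
For every $s \geq 1$ there is an $R \geq 2s$ with the following property. Suppose $\{U_i\}$ is a partition of $V$ into bounded sets with $R$-multiplicity at most $N+1$, and $\sigma$ is an ordered $N$-simplex of its $R$-nerve. Then there is an integer $(N-1)$-cochain $m_\sigma$ on $X_s$ such that
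\begin{enumerate}
\item $\delta m_\sigma = c_\sigma$,
\item $\abs{m_\sigma} \leq 2N+2$, and
\item $m_\sigma$ is supported in $Z_\sigma(R-s)$.
\end{enumerate}
\end{proposition}

The manifold hypothesis in Equation~\eqref{eq:range} enters through the next lemma.

\begin{lemma}\label{lem:spread}
Suppose $X$ is a manifold, $q \geq 1$ is an integer, and $u$ is an $\Rb/\Zb$-valued $n$-cochain on $X$ supported in a bounded set $Z$. Then
\begin{align*}
u = \overline{v} + \delta e,
\end{align*}
where $v$ is a real $n$-cochain with $\abs{v} \leq 1/q$, $e$ is an $\Rb/\Zb$-valued $(n-1)$-cochain, and both are supported in the $q$-neighborhood of $Z$.
\end{lemma}

\begin{proof}
Consider the dual graph, whose vertices are the $n$-simplices of $X$ and whose edges are the $(n-1)$-simplices. It is connected and infinite. Let $\mathcal{A}$ be the finite set of $n$-simplices at dual distance at most $q$ from a simplex on which $u \neq 0$. These simplices lie in the $q$-neighborhood of $Z$, and each connected component $Y$ of $\mathcal{A}$ has more than $q$ elements.

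Let $\theta_Y \in [0,1)$ represent the sum of the values of $u$ on $Y$. Define $v = \theta_Y/\#Y$ on each component $Y$ and $v=0$ off $\mathcal{A}$. Then $\abs{v} \leq 1/q$, and $u - \overline{v}$ has sum zero on each component.

The coboundary of the indicator of an oriented $(n-1)$-simplex is $+1$ on one adjacent $n$-simplex and $-1$ on the other. So, removing the leaves of a spanning tree of each $Y$ one at a time, we can write $u - \overline{v} = \delta e$ where $e$ vanishes off the edges of these trees.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:primitive}]
Apply Lemma~\ref{lem:straighten} at scale $s$ to obtain $T, H$ and constants $s_1, L_1$ (in the roles of $S,L$). Apply it again at scale $s_1$ to obtain $T', H'$ and constants $s_2, L_2$. Define
\begin{align*}
\rho = 2(N+1)s_2L_2, \qquad q = \lceil L_1 \rceil, \qquad R = \rho + 2s_2 + q + s_1 + 2s.
\end{align*}
These numbers do not depend on the partition. Now fix $\{U_i\}$ and $\sigma$ as in the statement and write $Z(t) = Z_\sigma(t)$. Let $P$ be the $R$-nerve and $f$ the $\rho$-smoothing of $\kappa$. \newline

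\noindent \textbf{Claim 1:} On $X_{s_2}$ we have $c_\sigma = c + \delta b_1$, where $c$ is a real $N$-cocycle, $\abs{c} \leq 1/L_2$, $\abs{b_1} \leq N$, and both $c$ and $b_1$ are supported in $Z(\rho+s_2)$.

\begin{proof}[Proof of Claim 1]
For $p_0,\dots,p_N \in P$, let $D(p_0,\dots,p_N)$ be the determinant of the matrix formed by their coordinates with indices in $\sigma$. By Hadamard's inequality,
\begin{align*}
\abs{D(p_0,\dots,p_N)} \leq \min\{1, \norm{p_1-p_0}_1\}.
\end{align*}

If $p_0,\dots,p_{N+1}$ lie in a common simplex of $P$, then
\begin{align}\label{eq:cocycle}
\sum_{j=0}^{N+1} (-1)^j D(p_0,\dots,\widehat{p_j},\dots,p_{N+1}) = 0.
\end{align}
If that simplex is $\sigma$, the left side is the expansion of a determinant whose first row $(1,\dots,1)$ is the sum of the other rows. Any other simplex of $P$ omits a vertex of $\sigma$, because $\dim P \leq N$, and then every term is zero.

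Let $c = D \circ f_*$ and $b_1 = D \circ \Pi$, where $\Pi$ is the prism with $\alpha = f$ and $\beta = \kappa$. Notice that $c_\sigma = D \circ \kappa_*$. By Observation~\ref{obs:smoothing}, the images under $f$ and $\kappa$ of the vertices of a simplex of $X_{s_2}$ lie in a common simplex of $P$. So Equation~\eqref{eq:cocycle} gives $\delta c = 0$ and $\delta b_1 = c_\sigma - c$. The same observation gives
\begin{align*}
\abs{c} \leq \frac{2(N+1)s_2}{\rho} = \frac{1}{L_2}.
\end{align*}
The prism on an $(N-1)$-simplex has $N$ terms, so $\abs{b_1} \leq N$.

Finally, if $c$ or $b_1$ is non-zero on a simplex $\tau$, then for each $i \in \sigma$ some vertex of $\tau$ is within $\rho$ of $U_i$. Hence $\tau \subset Z(\rho+s_2)$.
\end{proof}

\noindent \textbf{Claim 2:} On $X_{s_1}$ we have $c_\sigma = \delta b$, where $b$ is a real cochain supported in $Z(\rho+2s_2)$ and $\abs{b} \leq N+1$.

\begin{proof}[Proof of Claim 2]
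Since $N > n$, Equation~\eqref{eq:homotopy} gives $c = \delta(cH')$ on $X_{s_1}$. By Claim 1 and Lemma~\ref{lem:straighten}, $\abs{cH'} \leq L_2\abs{c} \leq 1$ and $cH'$ is supported in $Z(\rho+2s_2)$. So we can take $b = b_1 + cH'$.
\end{proof}

It remains to make $b$ integral. Since $\delta b = c_\sigma$ is an integer cochain, $\overline{b}$ is an $\Rb/\Zb$-valued cocycle of degree $N-1$ on $X_{s_1}$. Let $u$ be its restriction to $X$.

If $N \geq n+2$, then $u=0$ for dimension reasons, and we set $v=0$ and $e=0$. Otherwise $N-1=n$ and $X$ is a manifold, and we take $v$ and $e$ from Lemma~\ref{lem:spread}. In both cases $u = \overline{v} + \delta e$, $\abs{v} \leq 1/L_1$, and $v,e$ are supported in $Z(\rho+2s_2+q)$. By Equation~\eqref{eq:homotopy}, on $X_s$ we have
\begin{align*}
\overline{b} = uT + \delta(\overline{b}H) = \overline{vT} + \delta( eT + \overline{b}H ).
\end{align*}
Choose an orientation on each $(N-2)$-simplex of $X_s$, and let $a$ be the real lift of $eT + \overline{b}H$ whose values on these oriented simplices lie in $[0,1)$. Define
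\begin{align*}
m_\sigma = b - vT - \delta a.
\end{align*}
By construction $\overline{m_\sigma} = 0$, so $m_\sigma$ is an integer cochain. Since $T$ vanishes in degree $N$, we have $\delta(vT) = v\partial T = 0$. So $\delta m_\sigma = \delta b = c_\sigma$. An $(N-1)$-simplex has $N$ faces, so
\begin{align*}
\abs{m_\sigma} \leq \abs{b} + L_1\abs{v} + N\abs{a} \leq 2N+2.
\end{align*}
Finally, $vT$ and $a$ are supported in $Z(\rho+2s_2+q+s_1)$. So $m_\sigma$ is supported in $Z(\rho+2s_2+q+s_1+s) = Z(R-s)$.
\end{proof}

\section{Removing the top dimensional simplices}\label{sec:reduce}

In this section we prove Theorem~\ref{thm:dichotomy}. The main step is:

\begin{proposition}\label{prop:reduce}
Suppose $N$ satisfies Equation~\eqref{eq:range} and $\asdim V \leq N$. Then $\asdim V \leq N-1$.
\end{proposition}

\begin{proof}
We use two partitions, one much coarser than the other.

Fix $r \geq 2$. Choose a partition $\{U'_j\}$ of $V$ into non-empty sets of diameter at most some $D$, with $r$-multiplicity at most $N+1$. Let $Q$ be its $r$-nerve and let $h : V \rightarrow Q$ be the $(r-1)$-smoothing. Choose a point $p_j \in U'_j$ and identify the vertex $j$ of $Q$ with $p_j$. Then $Q$ is a subcomplex of $X_s$, where $s = 2r+2D$, and $\dim Q \leq N$.

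Let $R$ be given by Proposition~\ref{prop:primitive} for this $s$. Choose a partition $\{U_i\}$ of $V$ into uniformly bounded sets with $R$-multiplicity at most $N+1$, and let $P$ be its $R$-nerve. Since $s \leq R$, the map $\kappa$ defines a simplicial map $\kappa: Q \rightarrow P$. Order the vertices of $Q$ and of $P$. For each $N$-simplex $\sigma$ of $P$, fix a cochain $m_\sigma$ as in Proposition~\ref{prop:primitive}.

Call a simplex of $Q$ \emph{$\sigma$-special} if one of its vertices lies in $Z_\sigma(R-s)$. These simplices have the following properties.
\begin{enumerate}
\item All vertices of a $\sigma$-special simplex lie in $Z_\sigma(R)$.
\item A simplex is $\sigma$-special for at most one $\sigma$, and in that case $\kappa$ maps it into $\sigma$. This is because, for $p \in Z_\sigma(R)$, the ball $B(p,R)$ meets the $N+1$ sets indexed by $\sigma$ and hence no others.
\item A simplex with a $\sigma$-special face is $\sigma$-special.
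\item A simplex on which $m_\sigma$ or $c_\sigma$ is non-zero is $\sigma$-special. For $c_\sigma$ this uses that $s \leq R-s$.
\end{enumerate}
\ \newline
\noindent \textbf{Claim:} There is a map $\Theta$ from $Q$ to the $(N-1)$-skeleton of $P$ which maps $\sigma$-special simplices into $\partial\sigma$ and agrees with $\kappa$ on simplices that are not special. On each simplex it is $\Lambda$-Lipschitz for the $\ell^1$-metrics, where $\Lambda$ depends only on $N$.

\begin{proof}[Proof of Claim]
Let $\Theta = \kappa$ on the $(N-2)$-skeleton, and on every $(N-1)$-simplex on which all the $m_\sigma$ vanish.

Suppose $\tau$ is an $(N-1)$-simplex with $m_\sigma(\tau) \neq 0$. Then $\tau$ is $\sigma$-special, and $\kappa$ maps $\tau$ into the $(N-1)$-sphere $\partial\sigma$. Let $\Theta : \tau \rightarrow \partial\sigma$ be a piecewise linear map which agrees with $\kappa$ on $\partial\tau$ and whose difference class with $\kappa|_\tau$ in $\pi_{N-1}(\partial\sigma) = \Zb$ is $-m_\sigma(\tau)$.

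Next let $\tau$ be an $N$-simplex. If $\tau$ is not special, then $\Theta = \kappa$ on $\partial \tau$ and, by property (4), $\kappa(\tau)$ has dimension less than $N$. In this case let $\Theta = \kappa$ on $\tau$. If $\tau$ is $\sigma$-special, then $\Theta$ maps $\partial\tau$ to $\partial\sigma$. The map $\kappa : \partial\tau \rightarrow \partial\sigma$ has degree $c_\sigma(\tau)$, so $\Theta|_{\partial\tau}$ has degree
\begin{align*}
c_\sigma(\tau) - m_\sigma(\partial\tau) = 0.
\end{align*}
Since $N \geq 2$, it extends to a piecewise linear map $\tau \rightarrow \partial\sigma$.

Use the orderings to identify $\tau$ and $\sigma$ with standard simplices. Then each of the choices above is governed by the values of $\kappa$ on the vertices of $\tau$ and by the values of $m_\sigma$ on $\tau$ or on its faces. Since $\abs{m_\sigma} \leq 2N+2$, there are only finitely many possibilities for these data. We make one choice for each possibility, first in dimension $N-1$ and then in dimension $N$. This gives a Lipschitz constant which depends only on $N$.
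\end{proof}

Let $F = \Theta \circ h$. Each vector $F(x)$ has non-negative coordinates with sum one, and at most $N$ of them are non-zero. If $x,y \in V$ are adjacent, then $h(x)$ and $h(y)$ lie in a common simplex of $Q$ by Observation~\ref{obs:smoothing}, and so
\begin{align*}
\norm{F(x)-F(y)}_1 \leq \eta := \frac{2(N+1)\Lambda}{r-1}.
\end{align*}
Thus $F$ is $\eta$-Lipschitz on $V$.

Define a new partition $\{W_i\}$ of $V$ by placing $x$ in $W_i$, where $i$ is the first index at which $F_i(x)$ is maximal. Then $F_i \geq 1/N$ on $W_i$.

Suppose $t < 1/(N\eta)$ and $B(x,t)$ meets $W_i$. Then $F_i(x) \geq 1/N - \eta t > 0$. So $\{W_i\}$ has $t$-multiplicity at most $N$.

The sets $W_i$ are also uniformly bounded. Indeed, suppose $F_i(x) > 0$ and let $\tau$ be the smallest simplex of $Q$ containing $h(x)$. The vertices of $\tau$ are within $r+D$ of $x$. By the Claim and property (1), some vertex of $\tau$ is within $R$ of $U_i$. So $W_i$ lies in the $(R+r+D)$-neighborhood of $U_i$.

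Since $\Lambda$ does not depend on $r$, we have $1/(N\eta) \rightarrow \infty$ as $r \rightarrow \infty$. Hence $\asdim V \leq N-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Let $N = \asdim X$, which is finite. By Proposition~\ref{prop:reduce}, $N$ does not satisfy Equation~\eqref{eq:range}. So $N \leq n+1$, and $N \leq n$ when $X$ is a manifold. In the latter case $N \geq n$ by Lemma~\ref{lem:lower}.
\end{proof}

\part{Applications}

\section{The proof of Theorem~\ref{thm:main} and the corollaries}

Uniform contractibility is preserved by a homeomorphism which is a quasi-isometry. So Theorem~\ref{thm:triangulation} and Theorem~\ref{thm:dichotomy} give:

\begin{corollary}\label{cor:riemannian}
Suppose $M$ is a uniformly contractible Riemannian $n$-manifold of bounded geometry. Then $\asdim M$ is either $n$ or $\infty$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
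By Theorem~\ref{thm:rescaling}, $\Omega$ is bi-Lipschitz to a uniformly contractible Riemannian manifold of bounded geometry and finite asymptotic dimension. Now apply Corollary~\ref{cor:riemannian}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The universal cover of a finite aspherical simplicial complex has bounded geometry, is uniformly contractible, and is quasi-isometric to the fundamental group. So part (1) follows from part (2) of Theorem~\ref{thm:dichotomy}.

For part (2), the hypotheses imply that $\Gamma$ has a finite classifying complex of dimension $\cd \Gamma$, see~\cite[Theorem VIII.7.1]{Br1982}. We can take this complex to be simplicial. So if $\asdim\Gamma$ is finite, then it is at most $\cd\Gamma+1$ by Theorem~\ref{thm:dichotomy}. The inequality $\cd\Gamma \leq \asdim\Gamma$ for groups with a finite classifying complex is proved in~\cite{D2009}.
\end{proof}

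\begin{proof}[Proof of Corollary~\ref{cor:teich}]
Both $\Tc_g$ and $\Mod_g$ have finite asymptotic dimension~\cite{BBF2015}.

By Teichm\"uller's theorem, the open balls of the Teichm\"uller metric are homeomorphic to $\Rb^{6g-6}$. So $\Tc_g$ is uniformly contractible. By Royden's theorem this metric is the Kobayashi metric, and by the Bers embeddings $\Tc_g$ has the uniform squeezing property. Hence the K\"ahler--Einstein metric on $\Tc_g$ has bounded geometry and is bi-Lipschitz to the Teichm\"uller metric~\cite[Theorem 2]{Ye2009}. So $\asdim \Tc_g = 6g-6$ by Corollary~\ref{cor:riemannian}.

Finally, $\Mod_g$ has a torsion free subgroup $\Gamma$ of finite index with a finite classifying complex~\cite{I2002}, and $\cd\Gamma = 4g-5 \geq 3$ by a theorem of Harer~\cite{H1986}. Since $\Gamma$ is quasi-isometric to $\Mod_g$, the bounds follow from Corollary~\ref{cor:groups}.
\end{proof}

\begin{thebibliography}{DGK24}

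\bibitem[Att94]{A1994} O.~Attie. Quasi-isometry classification of some manifolds of bounded geometry. \emph{Math. Z.}, 216:501--527, 1994.

\bibitem[BBF15]{BBF2015} M.~Bestvina, K.~Bromberg, and K.~Fujiwara. Constructing group actions on quasi-trees and applications to mapping class groups. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 122:1--64, 2015.

\bibitem[BD08]{BD2008} G.~Bell and A.~Dranishnikov. Asymptotic dimension. \emph{Topology Appl.}, 155:1265--1296, 2008.

\bibitem[Ben03]{B2003} Y.~Benoist. Convexes hyperboliques et fonctions quasisym\'etriques. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 97:181--237, 2003.

\bibitem[Ber09]{Be2009} A.~Bernig. Hilbert geometry of polytopes. \emph{Arch. Math. (Basel)}, 92:314--324, 2009.

\bibitem[BHS17]{BHS2017} J.~Behrstock, M.~Hagen, and A.~Sisto. Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups. \emph{Proc. Lond. Math. Soc. (3)}, 114:890--926, 2017.

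\bibitem[BL08]{BL2008} S.~Buyalo and N.~Lebedeva. Dimensions of locally and asymptotically self-similar spaces. \emph{St. Petersburg Math. J.}, 19:45--65, 2008.

\bibitem[Bow20]{Bo2020} B.~Bowditch. Bilipschitz triangulations of Riemannian manifolds. Preprint, 2020.

\bibitem[Bro82]{Br1982} K.~Brown. \emph{Cohomology of groups}. Graduate Texts in Mathematics 87. Springer, 1982.

\bibitem[CG04]{CG2004} G.~Carlsson and B.~Goldfarb. On homological coherence of discrete groups. \emph{J. Algebra}, 276:502--514, 2004.

\bibitem[DGK24]{DGK2024} J.~Danciger, F.~Gu\'eritaud, and F.~Kassel. Convex cocompact actions in real projective geometry. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 57, 2024.

\bibitem[Dra09]{D2009} A.~Dranishnikov. Cohomological approach to asymptotic dimension. \emph{Geom. Dedicata}, 141:59--86, 2009.

\bibitem[Fra91]{F1991} S.~Frankel. Applications of affine geometry to geometric function theory in several complex variables, I. In \emph{Proc. Sympos. Pure Math.} 52, Part 2, pages 183--208. Amer. Math. Soc., 1991.

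\bibitem[Ger92]{Ge1992} S.~Gersten. Bounded cocycles and combings of groups. \emph{Internat. J. Algebra Comput.}, 2:307--326, 1992.

\bibitem[Gro93]{G1993} M.~Gromov. Asymptotic invariants of infinite groups. In \emph{Geometric group theory, Vol.~2}, London Math. Soc. Lecture Note Ser. 182. Cambridge Univ. Press, 1993.

\bibitem[Har86]{H1986} J.~Harer. The virtual cohomological dimension of the mapping class group of an orientable surface. \emph{Invent. Math.}, 84:157--176, 1986.

\bibitem[Iva02]{I2002} N.~Ivanov. Mapping class groups. In \emph{Handbook of geometric topology}, pages 523--633. North-Holland, 2002.

\bibitem[MO18]{MO2018} R.~Mineyama and S.~Oguni. On coarse geometric aspects of the Hilbert geometry. \emph{Monatsh. Math.}, 187:665--680, 2018.

\bibitem[Sap14]{S2014} M.~Sapir. A Higman embedding preserving asphericity. \emph{J. Amer. Math. Soc.}, 27:1--42, 2014.

\bibitem[Yam17]{Ya2017} T.~Yamauchi. Hereditarily infinite-dimensional property for asymptotic dimension and graphs with large girth. \emph{Fund. Math.}, 236:187--192, 2017.

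\bibitem[Yeu09]{Ye2009} S.-K.~Yeung. Geometry of domains with the uniform squeezing property. \emph{Adv. Math.}, 221:547--569, 2009.

\bibitem[Yu98]{Y1998} G.~Yu. The Novikov conjecture for groups with finite asymptotic dimension. \emph{Ann. of Math. (2)}, 147:325--355, 1998.

\bibitem[Zim16]{Z2016} A.~Zimmer. Gromov hyperbolicity and the Kobayashi metric on convex domains of finite type. \emph{Math. Ann.}, 365:1425--1498, 2016.

\end{thebibliography}

\end{document}
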